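\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bd}{\partial}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}

\title{Exotically knotted Lagrangian vanishing spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\renewcommand{\theenumi}{\roman{enumi}}

\begin{abstract}
We prove that the Milnor fiber of $x^2+y^3+z^8$ contains infinitely
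many Lagrangian spheres that are topologically isotopic and conjugate
under symplectomorphisms, while no two of them are smoothly isotopic.
More precisely, for eleven of Arnold's fourteen exceptional
singularities every vanishing sphere belongs to such a family. For
these singularities the homologically trivial part of the smooth
monodromy group is not finitely generated. The proof uses the
conjugacy of vanishing spheres to locate the support of a
one-parameter Seiberg--Witten invariant.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

This article deals with the Lagrangian knot problem of Eliashberg and
Polterovich \cite{EP97} in the case of spheres: must two homologous
Lagrangian spheres in a simply connected symplectic $4$-manifold be
smoothly isotopic? We show that the answer is negative for the most
classical Lagrangian spheres, the vanishing spheres of a surface
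singularity, and that it stays negative if one assumes the spheres to
be topologically isotopic.

\medskip

Our starting point is the following consequence of the irreducibility
of the discriminant (the definitions are in Section \ref{sec:PL}).

\begin{theorem}[cf.\ {\cite[vol.\ 2, \S3.2]{AGV}}] \label{thm:conj}
Up to isotopy, the vanishing spheres of an isolated hypersurface
singularity form a single orbit of the group generated by the Dehn
twists along them.
\end{theorem}

Amor\'os, Mu\~noz and Presas \cite{AMP} established this principle for
Donaldson's symplectic pencils, as a statement on the spheres
themselves rather than on their homology classes. They used it to pass
from one vanishing sphere to all the others. We use it in the same
way, in order to show that conjugate homologous spheres can be knotted
in the following sense.

\begin{definition}
A family of smooth spheres in a $4$-manifold is exotic if any two of
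them are related by an ambient isotopy through homeomorphisms, and no
two of them are smoothly isotopic as unoriented submanifolds.
\end{definition}

Our main result is

\begin{theorem} \label{thm:main}
Let $F$ be the Milnor fiber of one of the surface singularities
\begin{equation}\label{eq:list}
E_{13},\ E_{14},\ Z_{12},\ Z_{13},\ W_{12},\ W_{13},\
Q_{11},\ Q_{12},\ S_{11},\ S_{12},\ U_{12},
\end{equation}
and let $S\subset F$ be any vanishing sphere. There is a
symplectomorphism $\phi$ of $F$, a product of Dehn twists along
vanishing spheres, such that the Lagrangian spheres $\phi^k(S)$,
$k\in\Z$, form an exotic family.
\end{theorem}

The singularity $x^2+y^3+z^8$ is of type $E_{14}$. Notice that all the
pairs $(F,\phi^k(S))$ are symplectomorphic, so no invariant of the
complement can tell the spheres apart.

The proof also shows that the smooth monodromy group is much larger
than the homological one.

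\begin{theorem} \label{thm:torelli}
For the singularities \eqref{eq:list}, let
$G\subset\pi_0\Diff(F,\bd F)$ be generated by the Dehn twists along
vanishing spheres. The kernel of the action of $G$ on $H_2(F)$
surjects onto a free abelian group of infinite rank.
\end{theorem}

For tori, infinite families of homologous Lagrangians that are not
smoothly isotopic were found by Vidussi \cite{Vi} and by Fintushel and
Stern \cite{FS}. For spheres, the general results go in the opposite
direction. Homologous Lagrangian spheres are smoothly isotopic in
$T^*S^2$ \cite{EP93} and in all rational and ruled surfaces
\cite{BLW}. Seidel's symplectically knotted spheres \cite{Se99} are
obtained from squared Dehn twists, so they too are smoothly isotopic.
Exotic pairs of symplectic spheres are due to Hayden \cite{Ha}. We know
of no earlier infinite exotic family of Lagrangian spheres, and of no
earlier pair of homologous vanishing spheres in a Milnor fiber shown
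not to be smoothly isotopic. Our symplectic manifolds have boundary,
and we do not settle the closed case (Question \ref{question}).

The gauge theory we use is not new. The Seiberg--Witten invariant of a
diffeomorphism is Ruberman's \cite{Ru98}, as is the idea of proving
infinite generation by moving such an invariant around by conjugation
\cite{Ru99}. Baraglia \cite{Ba24} used it to obstruct smooth isotopies
of surfaces. The closest work is that of Konno, Lin, Mukherjee and
Mu\~noz-Ech\'aniz \cite{KLMM1}. Using monopole Floer homology, they
showed that the invariant detects the boundary twist on indefinite
fillings of minimally elliptic links, which include the three Milnor
fibers called $F_0$ below.

To knot a sphere one needs more: the boundary twist $\zeta$ of $F_0$
must fail to commute with a Dehn twist in a larger Milnor fiber $F$.
This requires knowing \emph{all} the spin$^c$ structures that detect
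$\zeta$, and here conjugacy enters. These structures form a finite set
invariant under the monodromy of $F_0$, so by Theorem \ref{thm:conj}
they are trivial on $F_0$. A congruence gives the converse. Theorem
\ref{thm:conj}, applied now to $F$, shows that some vanishing sphere
moves this set, and finally carries the conclusion to every vanishing
sphere.

The paper is arranged as follows. Section \ref{sec:PL} collects what we
need on vanishing spheres. In Section \ref{sec:SW} we determine the
support of the invariant of $\zeta$ in a closed $4$-manifold with
$b^+=2$. Section \ref{sec:cap} embeds our Milnor fibers in such
manifolds. Theorems \ref{thm:main} and \ref{thm:torelli} are proved in
Section \ref{sec:proofs}. In Section \ref{sec:beyond} we discuss larger
values of $b^+$ and prove a conditional result for them.

\section{Vanishing spheres of surface singularities} \label{sec:PL}

Let $f:(\C^3,0)\to(\C,0)$ have an isolated singularity with Milnor
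number $\mu$. Its Milnor fiber $F$ is a compact simply connected Stein
domain bounded by the link of $f$. A path from a regular value to a
critical value of a Morsification of $f$ determines a Lagrangian
\emph{vanishing sphere} $S\subset F$, with $S\cdot S=-2$. We write
$\tau_S$ for the Dehn twist along $S$, and
$G\subset\pi_0\Diff(F,\bd F)$ for the group generated by all the
$\tau_S$. The following facts are standard \cite{AGV,Se00,Se08}.

\begin{enumerate}
\item The twist $\tau_S$ is a symplectomorphism supported near $S$. It
acts on homology by the reflection $x\mapsto x+(x\cdot S)S$. Its class
in $G$ has order two and depends only on the smooth isotopy class of
the unoriented submanifold $S$. Moreover
$\tau_{\phi(S)}=\phi\tau_S\phi^{-1}$.
\item A distinguished system of paths gives spheres $S_1,\dots,S_\mu$
that form a basis of $H_2(F)$. The monodromy of $f$ is
$\psi=\tau_{S_1}\cdots\tau_{S_\mu}$.
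\item If $f$ is weighted homogeneous of degree $d$, then
$\zeta=\psi^d$ is isotopic, relative to the boundary, to a map
supported in a collar of $\bd F$. We call it the \emph{boundary
twist}. It acts trivially on $H_2(F)$ and on isotopy classes of spheres
in $F$, and it is central in $G$.
\item If $f$ is adjacent to a singularity $f_0$, then the Milnor fiber
$F_0$ embeds in $F$, and the vanishing spheres of $F_0$ are isotopic to
vanishing spheres of $F$.
\end{enumerate}

Let us recall why Theorem \ref{thm:conj} holds, following the scheme of
\cite{AMP}. The discriminant of the miniversal deformation is
irreducible, so its smooth part is connected. A path in the smooth part
joining two nodal fibers carries a small vanishing sphere of the first
to one of the second. Push this path off the discriminant and close it
up with the two vanishing paths. The parallel transport along the
resulting loop takes one vanishing sphere to the other, up to isotopy.
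By the Zariski--Lefschetz theorem the loop can be deformed into the
line of the Morsification, so its monodromy lies in $G$.

We shall use conjugacy through the next lemma. If $F$ is embedded in a
closed oriented $4$-manifold $X$, we let $G$ act on $X$ by extending
with the identity.

\begin{lemma} \label{lem:orbit}
Suppose that the intersection form of $F\subset X$ is nondegenerate and
indefinite. If $c\in H_2(X)$ has a finite $G$-orbit, then $c$ is
orthogonal to $H_2(F)$.
\end{lemma}

\begin{proof}
First, $V=H_2(F;\R)$ is an irreducible $G$-module. Indeed, a nonzero
vector $x$ of an invariant subspace has $x\cdot S\neq0$ for some
vanishing sphere $S$. The subspace contains $\tau_Sx-x$, and hence the
class of $S$. By Theorem \ref{thm:conj} it contains all the vanishing
classes, so it equals $V$.

The orthogonal projection of $c$ to $V$ has a finite orbit. If the
projection is not zero, its orbit spans $V$, so $G$ acts on $V$ through
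a finite group. Choose an invariant inner product. The positive
eigenspaces of the intersection form then add up to a proper nonzero
invariant subspace, which is a contradiction.
\end{proof}

Next we recall some properties of the fourteen exceptional unimodal
singularities, due to Arnold, Dolgachev and Gabrielov (see
\cite{AGV,Eb99}). Each has a resolution whose exceptional set is a
$(-1)$-sphere met transversely, once each, by three disjoint spheres of
squares $-p,-q,-r$. We denote this negative definite plumbing by
$R_{pqr}$. Its boundary, the link, is a rational homology sphere. The
Milnor lattice has signature $(2,\mu-2)$, where $\mu=24-p-q-r$. We sort
the triples $(p,q,r)$ by an integer $n$:
$$
\begin{array}{c|lll}
n=1 & E_{12}\,(2,3,7) & Z_{11}\,(2,3,8) & Q_{10}\,(2,3,9)\\ \hline
n=2 & E_{13}\,(2,4,5) & Z_{12}\,(2,4,6) & Q_{11}\,(2,4,7)\\
    & W_{12}\,(2,5,5) & S_{11}\,(2,5,6) & \\ \hline
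n=3 & E_{14}\,(3,3,4) & Z_{13}\,(3,3,5) & Q_{12}\,(3,3,6)\\
    & W_{13}\,(3,4,4) & S_{12}\,(3,4,5) & U_{12}\,(4,4,4)
\end{array}
$$
The list \eqref{eq:list} consists of the cases $n=2,3$. The Milnor
lattices of $E_{12}$, $Z_{11}$, $Q_{10}$ are, respectively,
\begin{equation}\label{eq:lattices}
U^2\oplus E_8,\qquad U^2\oplus E_7,\qquad U^2\oplus E_6 .
\end{equation}
Here $U$ is the hyperbolic plane and the root lattices are negative
definite. Each singularity in \eqref{eq:list} is adjacent to one of
these three:
\begin{gather*}
E_{14}\to E_{13}\to E_{12},\qquad Z_{13}\to Z_{12}\to Z_{11},\qquad
W_{13}\to W_{12}\to Z_{11},\\
Q_{12}\to Q_{11}\to Q_{10},\qquad S_{12}\to S_{11}\to Q_{10},\qquad
U_{12}\to S_{11}.
\end{gather*}
Each type has a weighted homogeneous member. After a weighted rescaling
any other member is an arbitrarily small perturbation of it on a fixed
ball, and so has the same smooth Milnor fiber and vanishing spheres.
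Thus (iii) applies to all the members.

\section{The Seiberg--Witten support of the boundary twist}
\label{sec:SW}

In this section $X$ is a closed, oriented, simply connected smooth
$4$-manifold with $b^+(X)=2$. We identify $H^2(X)$ with $H_2(X)$, and
spin$^c$ structures with characteristic classes. Those whose moduli
space has expected dimension $-1$ form the set
$$
\cK=\{c\in H_2(X) : c \text{ is characteristic},\ c^2=\sigma(X)+8\}.
$$

The space of positive definite planes $P\subset H^2(X;\R)$ is
contractible. We orient these planes coherently, which fixes a homology
orientation. Let $\cE=\{(P,y):y\in P\}$ be the tautological bundle and
$\cE^*$ the complement of its zero section, so that $\pi_1(\cE^*)=\Z$.
For any positive plane $P_0\cong\C$, the orthogonal projection to $P_0$
is injective on every positive plane. The class of a loop $(P_t,y_t)$
in $\pi_1(\cE^*)$ is the winding number of the projection of $y_t$.

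Let $\cP$ be the space of pairs $b=(g,\eta)$ of a metric and a
self-dual $2$-form. For $c\in\cK$ define
$$
\Phi_c:\cP\to\cE,\qquad
\Phi_c(g,\eta)=\big(H^+_g,\ 2\pi c^{+}+[\eta]\big),
$$
where $c^+$ is the projection of $c$ to the plane $H^+_g$ of self-dual
harmonic forms and $[\eta]$ is the harmonic part of $\eta$. With a
suitable sign convention for the perturbation, the Seiberg--Witten
equations have no reducible solutions exactly over
$\cP_c=\Phi_c^{-1}(\cE^*)$. For a fixed metric $\Phi_c$ is an affine
surjection onto $H_g^+$, so it induces an isomorphism
$\pi_1(\cP_c)\cong\pi_1(\cE^*)$. Orientation-preserving diffeomorphisms
act on everything by push-forward, and
$\Phi_{\phi c}(\phi b)=\phi\,\Phi_c(b)$.

Call $b$ \emph{regular} for $c$ if its moduli space is empty, as it is
for generic $b$. For a path $\gamma$ in $\cP_c$ with regular ends, let
$m(\gamma,c)\in\Z$ be the signed number of solutions along a generic
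perturbation of $\gamma$. We need the following properties.

\begin{proposition}[Ruberman \cite{Ru98}, Li--Liu \cite{LL}]
\label{prop:count}
\
\begin{enumerate}
\item The number $m(\gamma,c)$ is additive under concatenation and
invariant under homotopies in $\cP_c$ with fixed ends.
\item $m(\phi\gamma,\phi c)=\pm m(\gamma,c)$, with the sign $+$ if
$\phi$ preserves the homology orientation.
\item There is a sign $\epsilon_c=\pm1$ such that
$m(\gamma,c)=\epsilon_c w$ for every loop $\gamma$ whose image in
$\cE^*$ has winding number $w$.
\end{enumerate}
\end{proposition}

The last item is the wall-crossing formula for families, in the case
where $b_1=0$ and the Dirac operator has index one.

Let $\phi$ be a diffeomorphism acting trivially on homology. If $\gamma$
is a path in $\cP_c$ from a regular $b$ to $\phi b$, then
$\Phi_c\gamma$ is a loop. Let $w(\gamma,c)$ be its winding number and
put
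\begin{equation}\label{eq:SW}
\SW(\phi,c)=m(\gamma,c)-\epsilon_c\,w(\gamma,c),\qquad
\supp\phi=\{c\in\cK:\SW(\phi,c)\ne0\}.
\end{equation}
This is Ruberman's invariant in the form suited to $b^+=2$ (cf.\
\cite{KLMM1}).

\begin{lemma} \label{lem:support}
For each $c$, $\SW(\cdot\,,c)$ is a well-defined homomorphism on the
homologically trivial subgroup of $\pi_0\Diff(X)$. The set $\supp\phi$
is finite, and $\supp(\chi\phi\chi^{-1})=\chi(\supp\phi)$ for every
orientation-preserving diffeomorphism $\chi$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:count}, the value \eqref{eq:SW} does not
depend on $\gamma$. It does not depend on $b$ either, since a path
$\delta$ between two regular points and its translate $\phi\delta$ have
the same count and the same image in $\cE^*$. Additivity follows by
concatenation. If $\phi_t$ is an isotopy starting at the identity, the
path $\phi_tb$ consists of regular points and has constant image in
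$\cE^*$. Hence $\SW(\phi_1,c)=0$. We can always choose $\gamma$ with
$\Phi_c\gamma$ null-homotopic in $\cE^*$. This property is preserved by
$\chi$, so $\SW(\chi\phi\chi^{-1},\chi c)=\pm\SW(\phi,c)$.

For finiteness, choose $b$ regular for all $c$, and $\gamma$ contained
in all the $\cP_c$. This is possible because there are countably many
walls, each of codimension two. Since $c^2$ is constant on $\cK$, a
bound on $|c^+|$ at some plane of a given compact set holds for only
finitely many $c\in\cK$. The usual a priori estimate bounds $|c^+|$
whenever there is a solution along $\gamma$. Thus $m(\gamma,c)=0$ for
all but finitely many $c$. Next, extend the loop
$(H^+_{g_t},[\eta_t])$ to a map of a disk into the contractible space
$\cE$. For all but finitely many $c$ we have $2\pi|c^+|>|y|$ at every
point $(P,y)$ of this disk. Adding $2\pi c^+$ to $y$ then gives a
null-homotopy of $\Phi_c\gamma$ in $\cE^*$, so $w(\gamma,c)=0$.
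\end{proof}

The result on which the paper is based is

\begin{proposition} \label{prop:key}
Let $F_0\subset X$ be the Milnor fiber of a weighted homogeneous
singularity, with nondegenerate intersection form and $b^+(F_0)=2$. Let
$\zeta$ be its boundary twist. Then $\zeta$ acts trivially on $H_2(X)$,
and
$$
\supp\zeta=\{c\in\cK : c\cdot H_2(F_0)=0\}.
$$
\end{proposition}

\begin{proof}
Write $H_2(X;\R)=V\oplus V^\perp$ with $V=H_2(F_0;\R)$. The group $G_0$
generated by the twists of $F_0$ fixes $V^\perp$ pointwise, and
$\zeta=\psi^d$ fixes $V$ pointwise. This proves the first claim.

Since $\zeta$ is central in $G_0$, Lemma \ref{lem:support} shows that
$\supp\zeta$ is a finite $G_0$-invariant set. By Lemma \ref{lem:orbit}
it is contained in $V^\perp$.

For the reverse inclusion we look at $\psi$. It preserves the homology
orientation, because a reflection in a vector of negative square fixes
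some positive plane pointwise. It has no nonzero fixed vector in $V$.
Indeed, if $\psi x=x$, then
$\tau_{S_1}x-x=\tau_{S_2}\cdots\tau_{S_\mu}x-x$ lies both in the span
of $S_1$ and in the span of $S_2,\dots,S_\mu$. So it vanishes, and by
induction $x\cdot S_i=0$ for all $i$. Finally, $\psi$ has finite order
on $V$, so it preserves a positive plane $P_0\subset V$. Therefore
$\psi$ acts on $P_0\cong\C$ as a rotation $e^{2\pi i\alpha}$ with
$\alpha\notin\Z$.

Now let $c\in\cK\cap V^\perp$, so that $\psi c=c$. Let
$y_c:\cP_c\to\C^*$ be the second component of $\Phi_c$ followed by the
orthogonal projection to $P_0$. Then
\begin{equation}\label{eq:rot}
y_c(\psi b)=e^{2\pi i\alpha}\,y_c(b).
\end{equation}
Choose a path $\delta$ in $\cP_c$ from a regular point $b$ to $\psi b$,
and let $2\pi\theta$ be the change of the argument of $y_c$ along it.
By \eqref{eq:rot} we have $\theta\equiv\alpha$ modulo $\Z$, and the
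argument changes by the same amount along each $\psi^j\delta$. By
Proposition \ref{prop:count}(ii), $m(\psi^j\delta,c)=m(\delta,c)$. The
concatenation of $\delta,\psi\delta,\dots,\psi^{d-1}\delta$ goes from
$b$ to $\zeta b$. Using it in \eqref{eq:SW} we obtain
$$
\SW(\zeta,c)=d\,\big(m(\delta,c)-\epsilon_c\theta\big).
$$
This is not zero, because $m(\delta,c)$ is an integer and $\theta$ is
not.
\end{proof}

\section{Closing up the Milnor fibers} \label{sec:cap}

To apply Proposition \ref{prop:key} we must close up $F$ without
increasing $b^+$. The usual compactification by a K3 surface does not
do this. We use instead the known description of two of the links as
surgeries on the figure-eight knot. As the orientation is essential, we
include the derivation.

\begin{lemma} \label{lem:eight}
The links of $E_{13}$ and $E_{14}$, oriented as boundaries of their
Milnor fibers, are the $+2$ and $+3$ surgeries on the figure-eight
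knot.
\end{lemma}

\begin{proof}
The equations are $x^2+y^3+yz^5$ and $x^2+y^3+z^8$. So the links are
the double covers of $S^3$ branched along the closures of the
$3$-braids $\Delta^5$ and $(\sigma_1\sigma_2)^8$, where
$\Delta=\sigma_1\sigma_2\sigma_1$. These braids are conjugate to
$\Delta^4\sigma_1^n\sigma_2$, with $n=2$ and $n=3$ respectively. The
braid axis lifts to the binding of an open book whose page is a
one-holed torus. Its monodromy is $t_\bd\, t_1^n t_2$, where
$t_1,t_2,t_\bd$ are the right-handed twists along two curves meeting
once and along the boundary.

The open book with trivial monodromy is obtained by $0$-surgery on two
components of the Borromean rings. The third component is the binding,
and the two curves are meridians of the first two components. Each
right-handed twist amounts to a $-1$ surgery on its curve. Blowing down
the meridians, we obtain the Borromean rings with coefficients
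$(n,1,-1)$. Blowing down the last two components turns the first one
into the figure-eight knot with coefficient $n$.
\end{proof}

\begin{lemma} \label{lem:cap}
Let $F$ be the Milnor fiber of a singularity in \eqref{eq:list}, and
let $n\in\{2,3\}$ be as in the table. Then $F$ embeds in a closed
simply connected $4$-manifold $X$ with $b^+=2$ and $b^-=10+n$, in such
a way that no class of square $-1$ in $H_2(X)$ is orthogonal to
$H_2(F)$.
\end{lemma}

\begin{proof}
Let $R'$ be $R_{245}$ if $n=2$ and $R_{334}$ if $n=3$. Let $C'$ be the
trace of the $+n$ surgery on the figure-eight knot, with its
orientation reversed. It is simply connected and its form is
$\langle-n\rangle$. By Lemma \ref{lem:eight} we can form the closed
manifold $Z'=R'\cup C'$, which is simply connected and negative
definite.

The triple $(p,q,r)$ of our singularity is termwise at least that of
$R'$. Blow up $k=p+q+r-(13-n)$ points on the three outer spheres of
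$R'$, so that their squares become $-p,-q,-r$. The resulting negative
definite manifold $Z$ contains $R=R_{pqr}$. Let $C$ be the complement
of the interior of $R$ in $Z$, and put $X=F\cup C$, using $\bd F=\bd R$.

Both $R$ and $F$ are simply connected, so $\pi_1(X)=\pi_1(Z)=1$ by van
Kampen's theorem. The gluing is along a rational homology sphere, and
$C$ is negative definite with $b_2(C)=1+k$. Hence $b^+(X)=2$ and
$b_2(X)=\mu+1+k=12+n$.

Suppose that a class of square $-1$ is orthogonal to $H_2(F)$. It maps
to zero in $H_2(X,C)\cong\operatorname{Hom}(H_2(F),\Z)$, so it comes
from $H_2(C)$. This gives a class $u\in H_2(Z)$ of square $-1$
orthogonal to $H_2(R)$. The lattice
$H_2(Z)=H_2(Z')\oplus\langle-1\rangle^k$ is definite. So either $\pm u$
is one of the $k$ exceptional classes, or $u\in H_2(Z')$. The first
case is impossible, as each exceptional sphere meets a sphere of $R$
once. In the second case $u$ is orthogonal to $H_2(R')$, so as before
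it comes from $H_2(C')=\langle-n\rangle$. This is impossible for
$n=2,3$.
\end{proof}

\begin{proposition} \label{prop:class}
Let $F\subset X$ be as in Lemma \ref{lem:cap}, and let $F_0\subset F$
be the Milnor fiber of $E_{12}$, $Z_{11}$ or $Q_{10}$. There is a class
$c\in\cK$ that is orthogonal to $H_2(F_0)$ but not to $H_2(F)$.
\end{proposition}

\begin{proof}
By \eqref{eq:lattices}, $H_2(F_0)=U^2\oplus E_j$ with $j\in\{6,7,8\}$.
Thus $H_2(X)=U^2\oplus D$, where $D\supset E_j$ is a negative definite
unimodular lattice of rank $8+n\le11$. By the classification in these
ranks \cite[Ch.\ 16]{CS}, $D$ is $\langle-1\rangle^{8+n}$ or
$E_8\oplus\langle-1\rangle^n$. The roots of the first lattice form a
system of type $D_{8+n}$, which contains no $E_6$. So $D$ is the second
one. Each of its roots lies in one of the two summands, and therefore
the irreducible system $E_j$ lies in $E_8$.

Let $u_1,\dots,u_n$ be the standard basis of $\langle-1\rangle^n$. Since
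$U^2\oplus E_8$ is even, the two classes $c_\pm=\pm u_1+u_2+\dots+u_n$
are characteristic. They are orthogonal to $H_2(F_0)$ and have square
$-n=\sigma(X)+8$. If both were orthogonal to $H_2(F)$, then so would be
$u_1$, contrary to Lemma \ref{lem:cap}.
\end{proof}

\section{Knottedness of the vanishing spheres} \label{sec:proofs}

We can now prove the two theorems. Fix a singularity in
\eqref{eq:list}, an adjacency to $E_{12}$, $Z_{11}$ or $Q_{10}$, and
the embeddings $F_0\subset F\subset X$ of the previous section. By
facts (ii) and (iv) of Section \ref{sec:PL}, the boundary twist $\zeta$
of $F_0$ is represented by a product of Dehn twists along vanishing
spheres of $F$. We take this representative, which is a
symplectomorphism of $F$. It acts trivially on $H_2(F)\subset H_2(X)$.

The class $c$ of Proposition \ref{prop:class} belongs to $\supp\zeta$,
by Proposition \ref{prop:key}. Its $G$-orbit is infinite, by Lemma
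\ref{lem:orbit} applied to $F$. Hence
\begin{equation}\label{eq:moved}
\supp\zeta\ \text{ is finite, while }\
\bigcup_{\chi\in G}\chi(\supp\zeta)\ \text{ is infinite.}
\end{equation}

For the topological isotopy we use the following special case of a
theorem of Orson and Powell.

\begin{theorem}[\cite{OP}] \label{thm:OP}
Let $F$ be a compact simply connected $4$-manifold whose boundary is a
rational homology sphere. A homeomorphism that is the identity on
$\bd F$ and on $H_2(F)$ is topologically isotopic to the identity
relative to $\bd F$.
\end{theorem}

\noindent{\em Proof of Theorem \ref{thm:main}.}
By \eqref{eq:moved} the set $\supp\zeta$ is not $G$-invariant. So there
is a vanishing sphere $S'\subset F$ with
$\tau_{S'}(\supp\zeta)\neq\supp\zeta$.

Suppose that $\zeta^k(S')$ is smoothly isotopic to $\zeta^l(S')$, with
$j=k-l\neq0$. Then $\zeta^j(S')$ is isotopic to $S'$, so
$\zeta^j\tau_{S'}\zeta^{-j}=\tau_{S'}$ in $\pi_0\Diff(X)$. Equivalently,
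$\tau_{S'}\zeta^j\tau_{S'}^{-1}=\zeta^j$. By Lemma \ref{lem:support},
$\tau_{S'}$ preserves $\supp\zeta^j$. But
$\SW(\zeta^j,\cdot)=j\SW(\zeta,\cdot)$, so this set equals
$\supp\zeta$. This contradicts the choice of $S'$.

Now let $S$ be any vanishing sphere. By Theorem \ref{thm:conj} there is
a product $\chi$ of Dehn twists along vanishing spheres, and their
inverses, such that $\chi(S')$ is isotopic to $S$. Since
$\tau^{-1}$ and $\tau$ are smoothly isotopic, we may represent
$\chi\zeta\chi^{-1}\in G$ by a symplectomorphism $\phi$ that is a
product of such twists. The Lagrangian sphere $\phi^k(S)$ is smoothly
isotopic to $\chi\zeta^k(S')$, so no two of these spheres are smoothly
isotopic. On the other hand, $\phi$ acts trivially on $H_2(F)$. By
Theorem \ref{thm:OP} all of them are topologically isotopic to $S$.
\hfill$\Box$

\medskip

\noindent{\em Proof of Theorem \ref{thm:torelli}.}
Let $T\subset G$ be the kernel of the action on $H_2(F)$. Its elements
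act trivially on $H_2(X)$, because $\bd F$ is a rational homology
sphere. Lemma \ref{lem:support} gives a homomorphism
$$
\SW:T\longrightarrow\bigoplus_{c\in\cK}\Z ,
$$
whose image is free abelian. If the image had finite rank, the supports
of all the elements of $T$ would lie in one finite set. This
contradicts \eqref{eq:moved}, since $\chi\zeta\chi^{-1}\in T$ has
support $\chi(\supp\zeta)$. \hfill$\Box$

\begin{remark}
The same homomorphism is defined on the group of all homologically
trivial, compactly supported symplectic mapping classes of $F$, and it
kills the square of the Dehn twist along any Lagrangian sphere. So the
quotient of that group by all squared Dehn twists also surjects onto a
free abelian group of infinite rank.
\end{remark}

\section{Towards larger values of $b^+$} \label{sec:beyond}

Proposition \ref{prop:key} needs a maximal positive subspace of
$H_2(X;\R)$ to lie in the span of Lagrangian spheres. This cannot
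happen in a closed symplectic manifold, where the symplectic class is
positive and orthogonal to all of them. The method therefore leaves
open the following

\begin{question} \label{question}
Is there an exotic pair of Lagrangian spheres in a closed simply
connected symplectic $4$-manifold? Is there one among the vanishing
spheres of a surface of large degree in $\C\mathbb{P}^3$?
\end{question}

For larger Milnor fibers, conjugacy reduces the problem to the order of
a single diffeomorphism. Hypothesis $(*)$ below is the main theorem of
the preprint \cite{KLMM2}, where it is stated for all weighted
homogeneous singularities other than the rational double points. We do
not reprove it, and nothing in the previous sections depends on it.

\begin{theorem}
Let $F$ be the Milnor fiber of a weighted homogeneous isolated
singularity in $\C^3$. Assume that $\bd F$ is a rational homology
sphere, that $b^+(F)\geq3$, and that
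\begin{itemize}
\item[$(*)$] the monodromy $\psi$ has infinite order in
$\pi_0\Diff(F,\bd F)$.
\end{itemize}
Then every vanishing sphere of $F$ belongs to an infinite exotic family
of Lagrangian spheres.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the image of $G$ in $O(H_2(F))$, and let $T$ be the
kernel. We first note that $H_2(\Gamma;\Q)=0$. The singularity is not
simple, simple elliptic or a cusp, since those have $b^+\leq1$. By
Ebeling's theorem \cite{Eb84}, $\Gamma$ then has finite index in
$O(H_2(F))$, so it is a lattice in $O(b^+,b^-)$. The singularity is
adjacent to $A_3$, so $b^-\geq3$. Thus the symmetric space is
irreducible, not Hermitian, and of rank at least three. In degrees
below the rank, the real cohomology of a lattice is given by the
invariant forms on the symmetric space (Borel's theorem, in the range
proved in \cite{BS}). In degree two there are no such forms.

Let $\mathcal V$ be the set of smooth isotopy classes of vanishing
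spheres. By Theorem \ref{thm:conj}, $G$ is transitive on $\mathcal V$.
Hence all the orbits of the normal subgroup $T$ have the same
cardinality. By Theorem \ref{thm:OP}, it is enough to show that they
are infinite.

Suppose that they have $N<\infty$ elements. Let $A\subset T$ be the
subgroup acting trivially on $\mathcal V$. It commutes with all the
twists, so it is central in $G$. The group $T/A$ embeds in a product of
copies of the symmetric group on $N$ letters. It is therefore locally
finite, and so rationally acyclic. This gives
$H_2(G/A;\Q)=H_2(\Gamma;\Q)=0$. Also $H_1(G;\Q)=0$, because $G$ is
generated by involutions. The exact sequence
$$
H_2(G/A;\Q)\longrightarrow A\otimes\Q\longrightarrow H_1(G;\Q)
$$
now shows that $A$ is a torsion group. But $A$ contains the boundary
twist $\psi^d$, which contradicts $(*)$.
\end{proof}

\end{document}
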